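\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{innerassumption}{Assumption}
\newenvironment{assumption}[1]{\renewcommand\theinnerassumption{#1}\innerassumption}{\endinnerassumption}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\NN{{\mathcal N}}
\def\T{{\mathcal T}}
\def\eps{\varepsilon}

\title{Spin systems with positive rates and non-Gibbsian stationary measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
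We consider translation-invariant spin systems on $\Z^d$ with strictly positive flip rates of finite range. Liggett asked whether the stationary measures of such systems must be Gibbs measures. We show that the answer is negative in every dimension $d\ge2$. There is an open set of nearest-neighbor rates, containing attractive and isotropic ones, for which the system is exponentially ergodic and its stationary measure is not Gibbs for any absolutely summable potential. We also show that in one dimension the stationary measure of every attractive, exponentially ergodic system is Gibbs. Both proofs rest on a factorization of the law of the histories that lead to a given configuration.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Discussion of results}

A spin system on $\Z^d$ is a Markov process on $\{0,1\}^{\Z^d}$ with generator
\[
Lf(\eta)=\sum_{v\in\Z^d}c(v,\eta)\big(f(\eta^v)-f(\eta)\big),
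\]
where $\eta^v$ is $\eta$ with the spin at $v$ flipped. Throughout, the rates $c$ are translation invariant, strictly positive and of finite range. Reversible measures of such a system are Gibbs measures. One of the open problems in Liggett's book \cite[Chapter IV, Section 7]{Lig} asks whether, without reversibility, a translation-invariant stationary measure is still Gibbs for some potential. The question matters because the entropy theory of irreversible dynamics \cite{Kun,JK} starts from the hypothesis that such a Gibbs measure exists.

Our first result (Theorem \ref{th:main}) gives a negative answer for all $d\ge2$. The simplest example is the following. Particles die at rate $1$. A vacant site is filled at rate $\eps$ if all its neighbors are occupied, and at rate $\eps/z$ otherwise. This system is attractive, and it is exponentially ergodic for small $\eps$. We prove that its stationary measure is not Gibbs when $z$ is large and $\eps$ is small, and that this persists under all small changes of the nearest-neighbor rates.

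Our second result (Theorem \ref{th:one}) shows that such an example cannot exist on $\Z$. There, the stationary measure of every attractive, exponentially ergodic system is Gibbs. For this class of systems, Liggett's question therefore has a positive answer exactly when $d=1$.

Earlier positive answers for general irreversible rates are perturbative. They cover probabilistic cellular automata at high noise \cite{LMS} and weakly coupled systems \cite{MN}. The known non-Gibbsian stationary measures come from dynamics that violate one of the hypotheses. The voter model \cite{LS} and the automata with one-sided noise of Fern\'andez and Toom \cite{FT} do not have positive rates, and the cluster dynamics of Martinelli and Scoppola \cite{MS} is not local. Loss of the Gibbs property at finite times is also well known \cite{EFHR}. Stationary examples with positive local rates have long been expected \cite{EFS}, but to our knowledge none had been established for spin systems. The most discussed candidate is Toom's model at low noise, and our results do not settle that case.

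We share the viewpoint of histories with Lacker, Ramanan and Wu \cite{LRW}. They showed that for locally interacting diffusions the likelihood of the \emph{histories} is a product of factors attached to closed neighborhoods. The histories thus form a second-order Markov random field, even though the state at a fixed time may have no Markov property. (For automata, a related space-time description is in \cite{GKLM}.) We consider the histories that determine a stationary configuration, and prove the factorization we need in Proposition \ref{pr:factor}. It allows us to cut the histories along a contour and translate those inside, at a cost proportional to the size of the contour. We find that, given that a large region is fully occupied, the \emph{ages} of its particles have checkerboard order. In one dimension the same kind of factorization gives a renewal structure instead.

Several ingredients are borrowed. Detecting non-Gibbsianness through a phase transition of hidden variables goes back to Griffiths, Pearce and Israel; see \cite{EFS}. The translation of the interior of a contour is Dobrushin's argument for the hard-core model \cite{Dob}, and the backward construction is the clan of ancestors of \cite{FFG}. Theorem \ref{th:one} is in the spirit of \cite{MOS}, where it is shown that the boundary of a weakly mixing planar system has no phase transition.

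The results are stated in Section \ref{sec:main} and proved in Sections \ref{sec:factor}--\ref{sec:one}.

\subsection{Notation and basic definitions}

Distances in $\Z^d$ are measured in the $\ell^1$ norm $|\cdot|$. We write $N_v=\{u:|u-v|\le1\}$, $N(A)=\bigcup_{v\in A}N_v$ and $k=|N_v|=2d+1$. A \emph{polymer} is a finite nonempty set that is connected by steps of length at most $2$. The \emph{components} of a finite set are its maximal polymers. If $C$ and $C'$ are distinct components, then $N(C)$ and $N(C')$ are disjoint.

The constant configurations are $\mathbf 0$ and $\mathbf 1$. A spin system is \emph{attractive} if $c(v,\eta)$ is increasing in $\eta$ on $\{\eta_v=0\}$ and decreasing on $\{\eta_v=1\}$. It is \emph{exponentially ergodic} if it has a stationary measure $\mu$ such that the expectation of each local function converges to its $\mu$-mean exponentially fast, uniformly in the initial state. In that case $\mu$ is the only stationary measure, and so it is translation invariant.

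\begin{definition}
A probability measure on $\{0,1\}^{\Z^d}$ is \emph{Gibbs} if it satisfies the DLR equations for a potential $(\Phi_A)$ with $\sum_{A\ni v}\|\Phi_A\|_\infty<\infty$ for every $v$.
\end{definition}

We use the following characterization \cite{Koz,EFS}. A measure $\mu$ is Gibbs if and only if, for each $v$, the conditional probability $\mu(\eta_v=1\,|\,\eta_u,\,u\ne v)$ has a version that is continuous and takes values in $(0,1)$.

\section{Main results}\label{sec:main}

\subsection{The case of two or more dimensions}

\begin{assumption}{\textbf{A}}\label{as:A}
We say that $c$ satisfies Assumption \ref{as:A} with parameters $z\ge1$ and $\eps\in(0,1)$ if $c(v,\eta)$ depends only on the spins in $N_v$ and the following hold:
\begin{enumerate}
\item[(\textbf{A}.1)] If $\eta_v=1$, then $1-\eps\le c(v,\eta)\le1$.
\item[(\textbf{A}.2)] If $\eta_v=0$ and all neighbors of $v$ are occupied, then $\eps/2\le c(v,\eta)\le\eps$.
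\item[(\textbf{A}.3)] If $\eta_v=0$ and some neighbor of $v$ is vacant, then $\eps/(2z)\le c(v,\eta)\le\eps/z$.
\end{enumerate}
\end{assumption}

\begin{theorem}\label{th:main}
Let $d\ge2$. There is $z_0=z_0(d)$, and for each $z\ge z_0$ there is $\eps_0=\eps_0(d,z)>0$, with the following property. If $c$ satisfies Assumption \ref{as:A} with parameters $z$ and $\eps\le\eps_0$, then the spin system is exponentially ergodic, and for its stationary measure $\mu$ no version of $\mu(\eta_0=1\,|\,\eta_u,\,u\ne0)$ is continuous at $\mathbf 1$. In particular, $\mu$ is not Gibbs.
\end{theorem}

The proof is given in Section \ref{sec:shift}.

\begin{remark}\label{re:open}
The rates satisfying Assumption \ref{as:A} form a set with nonempty interior in the finite-dimensional space of nearest-neighbor rates. The set includes the attractive example of the introduction. For small $\eps$, all these rates satisfy the classical ergodicity criterion of \cite[Theorem I.4.1]{Lig}, so that criterion does not imply the Gibbs property. There is no conflict with \cite{MN}: our interaction is small compared with the death rate, but not compared with the smallest birth rate.
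\end{remark}

\subsection{The one-dimensional case}

\begin{assumption}{\textbf{B}}\label{as:B}
We say that $c$ satisfies Assumption \ref{as:B} if $d=1$ and the spin system is attractive and exponentially ergodic. The range of the rates may be any finite number.
\end{assumption}

\begin{theorem}\label{th:one}
Suppose $c$ satisfies Assumption \ref{as:B}, and let $\mu$ be the stationary measure. There are $C,\gamma>0$ and a version $g$ of $\mu(\eta_0=1\,|\,\eta_u,\,u\ne0)$ such that $\gamma\le g\le1-\gamma$ and
\[
|g(\eta)-g(\eta')|\le Ce^{-\gamma n}\quad\text{whenever }\eta=\eta'\text{ on }[-n,n].
\]
In particular, $\mu$ is Gibbs.
\end{theorem}

The proof is given in Section \ref{sec:one}. The two theorems and Remark \ref{re:open} combine to give the following.

\begin{corollary}
Every attractive, exponentially ergodic spin system on $\Z^d$ has a Gibbs stationary measure if and only if $d=1$.
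\end{corollary}

\section{Factorization of the stationary histories}\label{sec:factor}

In this section and the next, Assumption \ref{as:A} holds and $k\eps\le1/2$.

\subsection{Construction of the stationary measure}

Define a function $\varphi$ of the spins in $N_v$, with values in $[0,1]$, by
\[
\varphi(\eta)=c(v,\eta)/\eps\ \text{ if }\eta_v=0,\qquad
\varphi(\eta)=(1-c(v,\eta))/\eps\ \text{ if }\eta_v=1.
\]
Give each site an independent rate-one Poisson process of \emph{marks}. With probability $1-\eps$, a mark is a \emph{reset} and sets the spin to $0$. Otherwise it is an \emph{update} and carries an independent uniform label in $(0,1)$. An update sets the spin to $1$ if its label is less than $\varphi$, and to $0$ otherwise. The resulting flip rates are $c$.

We measure time backward from $0$ and call it \emph{age}. A \emph{query} $(u,s)$ asks for the spin at $u$ produced by the marks of age greater than $s$. It is answered by the youngest such mark at $u$. A reset answers $0$. An update of age $t$ issues the queries $(u',t)$, $u'\in N_u$, and computes its answer from theirs.

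By comparison with a branching process, a query at age $0$ leaves on average at most $e^{-(1-k\eps)t}$ queries pending at age $t$. Hence the system is exponentially ergodic, and the answers to the queries $(v,0)$, $v\in\Z^d$, have law $\mu$.

\subsection{The factorization}

For finite $A\subset\Z^d$, let
\[
\rho(A)=\mu(\eta_v=1\text{ for all }v\in A).
\]
Under $\P_A$, let $\tau=(\tau_v)_{v\in\Z^d}$ have independent standard exponential coordinates on $A$ and vanish off $A$. For any finitely supported $\tau\ge0$, define the set of \emph{young} sites
\[
Y(\tau)=\{v:\tau_v<\tau_u\text{ for every neighbor }u\text{ of }v\}.
\]
No two young sites are adjacent. Set $\theta=(16z)^k\eps$.

\begin{proposition}\label{pr:factor}
There are translation-covariant functions $b_v(\tau)$ and $\zeta_C(\tau)$, indexed by sites and by polymers, such that:
\begin{enumerate}[(i)]
\item $b_v$ depends only on $\tau_{N_v}$, takes values in $[1/4,1]$, and equals $1$ if $\tau_{N_v}=0$.
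\item $\zeta_C$ depends only on $\tau_{N(N(C))}$, takes values in $[0,\theta^{|C|}]$, and vanishes if $\tau_{N(C)}=0$.
\item For every finite $A$,
\begin{equation}\label{eq:factor}
\rho(A)=(\eps/z)^{|A|}\,\E_A\big[z^{|Y(\tau)\cap A|}\,G(\tau)\big],
\qquad
G=\Big(\prod_v b_v\Big)\sum_{D}\prod_{C}\zeta_C ,
\end{equation}
where $D$ ranges over the finite subsets of $\Z^d$ and $C$ over the components of $D$.
\end{enumerate}
\end{proposition}

\begin{proof}
For all spins in $A$ to equal $1$, the youngest mark at each $v\in A$ must be an update. This has probability $\eps^{|A|}$, and we condition on it. Call these updates \emph{top} updates and all other updates \emph{deep}. The ages $\tau_v$ of the top updates, extended by $0$ off $A$, have law $\P_A$. Given $\tau$, the marks at $v$ of age greater than $\tau_v$ form marked Poisson processes $\xi_v$, which are independent over $v$.

Let every top update issue its queries. Give the answer $1$ to every query $(u,s)$ with $s<\tau_u$, and answer all other queries as before. Let $\sigma_v\in\{0,1\}^{N_v}$ be the answers received by the top update at $v$. These do not depend on the top labels. By induction from the oldest top update to the youngest, all top updates output $1$ if and only if the label at each $v\in A$ is less than $\varphi(\sigma_v)$. Thus
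\begin{equation}\label{eq:weight}
\rho(A)=\eps^{|A|}\,\E\Big[\prod_{v\in A}\varphi(\sigma_v)\Big].
\end{equation}

Fix $\tau$, and let $\mathbf D$ be the almost surely finite set of sites at which some query reaches a deep update. For a polymer $C$, consider the search in which only top updates, and deep updates at sites of $C$, issue queries. Let $E_C$ be the event that in this search the sites of $N(C)$ at which a deep update is reached are exactly those of $C$. Let $E_v$ be the event that no query issued by a top update reaches a deep update at $v$. Since the sets $N(C)$ are disjoint for distinct components $C$ of $D$,
\[
\{\mathbf D=D\}=\bigcap_{C}E_C\ \cap\bigcap_{v\notin N(D)}E_v .
\]
The event $E_v$ depends only on $\xi_v$ and $\tau_{N_v}$. The event $E_C$ depends only on $\xi_{N(C)}$ and $\tau_{N(N(C))}$.

On $\{\mathbf D=D\}$, a query $(u,s)$ with $u\notin D$ has answer $1_{\{s<\tau_u\}}$. So for $v\in A\setminus N(D)$ the pattern $\sigma_v$ equals $\sigma_v^0:=(1_{\{\tau_v<\tau_u\}})_{u\in N_v}$. For $v\in A\cap N(C)$, the set $N_v$ meets no other component of $D$. Hence $\sigma_v$ equals the pattern $\sigma^C_v$ computed by giving the answer $1_{\{s<\tau_u\}}$ at all $u\notin C$, and this is a function of $\xi_C$ and $\tau_{N(N(C))}$. By independence of the $\xi_v$,
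\[
\E\Big[\prod_{v\in A}\varphi(\sigma_v)\,\Big|\,\tau\Big]=\sum_D\ \prod_{v\notin N(D)}w_v\ \prod_C a_C,
\]
where
\[
w_v=\P(E_v\,|\,\tau)\,\varphi(\sigma^0_v)^{1_{\{\tau_v>0\}}},\qquad
a_C=\E\Big[1_{E_C}\prod_{v\in N(C):\,\tau_v>0}\varphi(\sigma^C_v)\,\Big|\,\tau\Big].
\]

At most $k$ top updates query $v$, so $\P(E_v\,|\,\tau)\ge1-k\eps\ge1/2$. In the pattern $\sigma^0_v$ the site $v$ is vacant, and all its neighbors are occupied exactly when $v\in Y(\tau)$. Put $b_v=zw_v$ if $\tau_v>0$ and $v\notin Y(\tau)$, and put $b_v=w_v$ otherwise. Then (i) follows from (\textbf{A}.2) and (\textbf{A}.3), and $w_v\ge1/(4z)$ for all $v$.

To bound $a_C$, process the queries addressed to $C$ one at a time. Top updates issue at most $k|C|$ of them. Each query discovers a new deep update with conditional probability at most $\eps$, and that update issues at most $k$ further queries. On $E_C$ there are therefore $|C|$ discoveries among the first $2k|C|$ queries, which gives $a_C\le(4^k\eps)^{|C|}$. Setting $\zeta_C=a_C/\prod_{v\in N(C)}w_v$ proves (ii), and (iii) follows from \eqref{eq:weight}.
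\end{proof}

The number of polymers of size $j$ containing a given site grows at most exponentially in $j$. From now on we take $\eps$ so small, given $z$ and $d$, that
\begin{equation}\label{eq:small}
\sum_{C\ni0}\theta^{|C|}\le1 .
\end{equation}
The next lemma shows that rearranging the ages changes $G$ only through the places where they are cut.

\begin{lemma}\label{le:compare}
Let $\tau,\tau'$ be finitely supported, let $U$ be a finite set, and let $\pi$ be a permutation of $\Z^d$. Suppose that for every finite $D$ disjoint from $U$, the map $\pi$ sends the components of $D$ to those of $\pi(D)$. Suppose also that on each such component $C$, the map $\pi$ is a translation by some vector $a$, with $\tau'_{u+a}=\tau_u$ for all $u\in N(N(C))$. Then $G(\tau)\le(4e)^{|U|}G(\tau')$.
\end{lemma}

\begin{proof}
For $v\notin U$ we have $b_{\pi(v)}(\tau')=b_v(\tau)$. Hence $\prod_vb_v(\tau)\le4^{|U|}\prod_vb_v(\tau')$. Separating the components that meet $U$ from the others, and using \eqref{eq:small}, we get
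\[
\sum_D\prod_C\zeta_C(\tau)
\le\prod_{C:\,C\cap U\ne\emptyset}(1+\theta^{|C|})\sum_{D:\,D\cap U=\emptyset}\prod_C\zeta_C(\tau)
\le e^{|U|}\sum_{D}\prod_C\zeta_C(\tau').
\]
The last step uses the weight-preserving injection $D\mapsto\pi(D)$.
\end{proof}

\subsection{An illustrative example}

The following informal computation is not used in the proofs, but it shows where irreversibility enters.

\begin{example}
Let particles die at rate $1$, and let a vacant site with $j$ occupied neighbors be filled at a small rate $\beta(j)$. To leading order, $\rho(A)=\E_A\prod_{v\in A}\beta(j_v)$, where $j_v$ is the number of neighbors of $v$ that are older than $v$. In the reversible case $\beta(j)=\beta(0)\lambda^j$. Since $\sum_vj_v$ is the number of edges in $A$, the product does not depend on $\tau$, and the ages remain independent. For the example of the introduction, the product is proportional to $z^{|Y(\tau)\cap A|}$. The young sites then behave like a hard-core gas of large fugacity, and they crystallize on one of the two sublattices.
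\end{example}

\section{Failure of the Gibbs property in two or more dimensions}\label{sec:shift}

Let $d\ge2$ and $\Lambda=\Lambda_n=\{v:|v|\le n\}$. Call a site $v$ \emph{black} if $|v|\equiv n\pmod2$, and \emph{white} otherwise. In this section $C_1,C_2,\ldots$ depend only on $d$.

Set $F(\tau)=z^{|Y(\tau)|}G(\tau)$. If $\tau$ vanishes off $\Lambda$, then $Y(\tau)\subset\Lambda_{n-1}$, since every other site has a neighbor outside $\Lambda$. For $y\in\Lambda_{n-1}$, the site $y$ is almost surely young under $\P_{\Lambda\setminus\{y\}}$. Therefore \eqref{eq:factor} gives
\begin{equation}\label{eq:rhoF}
\rho(\Lambda)=(\eps/z)^{|\Lambda|}\,\E_\Lambda F,\qquad
\rho(\Lambda\setminus\{y\})=\eps^{-1}(\eps/z)^{|\Lambda|}\,\E_{\Lambda\setminus\{y\}}F .
\end{equation}

\subsection{Translating the interior of a contour}

The outermost sites that can be young are white. The next proposition shows that the two colors remain distinguishable at any distance from the boundary.

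\begin{proposition}\label{pr:shift}
There is $z_0(d)$ such that the following holds if $z\ge z_0$ and \eqref{eq:small} is satisfied. For every $n\ge2$, every black $y\in\Lambda_{n-2}$ and every unit vector $a\in\Z^d$,
\[
\rho(\Lambda\setminus\{y\})\le\tfrac12\,\rho(\Lambda\setminus\{y+a\}).
\]
\end{proposition}

\begin{proof}
Let $\tau$ be positive exactly on $\Lambda\setminus\{y\}$, and write $Y=Y(\tau)$. Let $Y_b$ be the set of black sites in $Y$, so that $y\in Y_b\subset\Lambda_{n-2}$. Let $S_0$ be the nearest-neighbor connected component of $N(Y_b)$ containing $y$. Let $S$ be the complement of the infinite connected component of $\Z^d\setminus S_0$. Then $S\subset\Lambda_{n-1}$, and both $S$ and its complement are connected. Let $m$ be the number of edges leaving $S$, and let $\Gamma$ be the set of their endpoints.

\medskip\noindent
\emph{Claim 1.} Every edge leaving $S$ joins a white site in $S$ to a black site outside $S$, and $\Gamma\cap Y=\emptyset$.

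\smallskip
Such an edge joins some $u\in S_0$ to some $v\notin S_0$. The black sites of $N(Y_b)$ belong to $Y_b$, so all their neighbors are in $N(Y_b)$. Hence $u$ is white. It is adjacent to $Y_b$, so $u\notin Y$. The site $v$ is black, and $v\in Y$ would imply $v\in S_0$. This proves the claim.

\medskip
Split $S$ into maximal runs of the form $\{v,v+a,\ldots,v+ja\}$. By Claim 1, each run begins and ends with a white site. The number of runs therefore equals the number of white sites of $S$ minus the number of black sites. It is thus the same for all $2d$ choices of $a$, and so it equals $m/(2d)$.

Let $S_1$ be the set of first sites of the runs. Let $\pi$ be the permutation that sends the last site of each run to its first site, translates the other sites of $S$ by $a$, and fixes all sites outside $S$. The last sites lie in $\Gamma$, so they are not young. Consequently $\pi(v)=v+a$ for $v\in Y\cap S$, and
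\begin{equation}\label{eq:gain}
Y':=\pi(Y)\cup S_1\qquad\text{satisfies}\qquad|Y'|=|Y|+m/(2d).
\end{equation}
Put $B_-=Y'\cap\Gamma$. This is a set of white sites of $S$, and it contains $S_1$. Let $B_+$ be the set of neighbors of sites in $B_-$. It consists of black sites of $\Lambda$.

\medskip\noindent
\emph{Claim 2.} $B_+\cap Y'=\emptyset$.

\smallskip
Suppose that $u\in Y'$ is adjacent to $v\in B_-$. If $u\notin S$, then $u\in Y\cap\Gamma$, contrary to Claim 1. So $u\in S$. Since $u$ is black, $u\notin S_1$, and hence $u-a\in Y\cap S$. By Claim 1, all neighbors of $u-a$ lie in $S$. In particular $v-a\in S$, so $v\notin S_1$. Thus $v-a\in Y$, and $Y$ contains the adjacent sites $u-a$ and $v-a$. This contradiction proves the claim.

\medskip
Define $\tilde\tau$ by $\tilde\tau_{\pi(v)}=\tau_v$, and set
\[
\tau'_v=\begin{cases}1-e^{-\tilde\tau_v},&v\in B_-,\\ 1+\tilde\tau_v,&v\in B_+,\\ \tilde\tau_v,&\text{otherwise.}\end{cases}
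\]
Since $\pi(y)=y+a$ lies in $Y'$, it does not lie in $B_+$. So $\tau'$ is positive exactly on $\Lambda\setminus\{y+a\}$.

\medskip\noindent
\emph{Claim 3.} $Y'\subset Y(\tau')$.

\smallskip
Let $v\in Y'$, and let $u$ be a neighbor of $v$. If $v\in B_-$, then $\tau'_v<1\le\tau'_u$. Otherwise $v\notin\Gamma$. By Claim 2 we have $v\notin B_+$, and hence $u\notin B_-$. So $\tau'_v=\tilde\tau_v$ and $\tau'_u\ge\tilde\tau_u$, and it remains to check that $\tilde\tau_v<\tilde\tau_u$. If $v\notin S$, then $v\in Y$ and $u\notin S$, so this is immediate. If $v\in S$, then $u\in S$ and $v-a\in Y\cap S$. Claim 1 gives $u-a\in S$, whence $\tilde\tau_v=\tau_{v-a}<\tau_{u-a}=\tilde\tau_u$. This proves the claim.

\medskip
Let $U$ be the set of sites within distance $4$ of $\Gamma$, so that $|U|\le C_1m$. A polymer $C$ disjoint from $U$ lies entirely inside or entirely outside $S$, and so does $N(N(C))$. Moreover, $N(N(C))$ is at distance at least $3$ from $\Gamma$, while $B_-\cup B_+$ is within distance $1$ of $\Gamma$. Hence, for $u\in N(N(C))$, we have $\tau'_{u+a}=\tau_u$ in the first case and $\tau'_u=\tau_u$ in the second. Polymers on opposite sides remain at distance greater than $2$ after $\pi$ is applied. So Lemma \ref{le:compare} applies, and together with \eqref{eq:gain} and Claim 3 it gives
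\begin{equation}\label{eq:Fgain}
F(\tau)\le C_2^m\,z^{-m/(2d)}F(\tau').
\end{equation}

Now fix a possible value of $(S,B_-)$. The formula for $\tau'$ then defines a map on all age fields. Each of the maps $t\mapsto1-e^{-t}$ and $t\mapsto1+t$ sends the standard exponential law to a measure whose density with respect to that law is at most $e$. Also $|B_-|+|B_+|\le km$. The image of $\P_{\Lambda\setminus\{y\}}$ under $\tau\mapsto\tau'$ is therefore at most $e^{km}\P_{\Lambda\setminus\{y+a\}}$. By \eqref{eq:Fgain}, the contribution of this value of $(S,B_-)$ to $\E_{\Lambda\setminus\{y\}}F$ is at most
\[
C_3^m\,z^{-m/(2d)}\,\E_{\Lambda\setminus\{y+a\}}F .
\]
Given $S$, there are at most $2^m$ choices of $B_-$. For $d\ge2$, the number of finite connected sets containing $y$, with connected complement and $m$ boundary edges, is at most $C_4^m$; this is the usual contour count \cite{LM}. Thus
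\[
\E_{\Lambda\setminus\{y\}}F\le\sum_{m\ge1}\big(2C_3C_4\,z^{-1/(2d)}\big)^m\ \E_{\Lambda\setminus\{y+a\}}F .
\]
The sum is at most $1/2$ for $z\ge z_0:=(6C_3C_4)^{2d}$. The proposition now follows from \eqref{eq:rhoF}.
\end{proof}

\subsection{Proof of the discontinuity}

\begin{proof}[Proof of Theorem \ref{th:main}]
Fix $z\ge z_0$, and let $\eps$ be small enough that $k\eps\le1/2$ and \eqref{eq:small} holds. Exponential ergodicity was shown in Section \ref{sec:factor}. For $y\in\Lambda_{n-1}$, put
\[
p_n(y)=\mu\big(\eta_y=1\,\big|\,\eta_v=1\text{ for all }v\in\Lambda_n\setminus\{y\}\big)=\frac{\rho(\Lambda_n)}{\rho(\Lambda_n\setminus\{y\})}.
\]

We first bound $p_n(y)$ from below. Changing only $\tau_y$ changes $|Y(\tau)|$ by at most $k$. It changes $G$ by a factor of at most $C_5$, by Lemma \ref{le:compare} with $U=N(N_y)$ and $\pi$ the identity. Hence \eqref{eq:rhoF} gives
\begin{equation}\label{eq:lower}
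p_n(y)\ge\eps z^{-k}/C_5 .
\end{equation}

Fix a unit vector $a$. For even $n$, apply Proposition \ref{pr:shift} with $y=0$. For odd $n\ge3$, apply it with $y=a$ and the vector $-a$. We obtain
\begin{equation}\label{eq:osc}
p_n(0)\ge2p_n(a)\ \text{ for even }n,\qquad p_n(a)\ge2p_n(0)\ \text{ for odd }n .
\end{equation}

Suppose that some version $g$ of $\mu(\eta_0=1\,|\,\eta_u,\,u\ne0)$ were continuous at $\mathbf 1$. The number $p_n(0)$ is an average of $g$ over configurations equal to $1$ on $\Lambda_n\setminus\{0\}$, so $p_n(0)\to g(\mathbf 1)$. By translation invariance, $p_n(a)\to g(\mathbf 1)$ as well. Then \eqref{eq:osc} forces $g(\mathbf 1)=0$, which contradicts \eqref{eq:lower}.
\end{proof}

\section{Proof of the Gibbs property in one dimension}\label{sec:one}

Let Assumption \ref{as:B} hold, and let $R\ge1$ bound the range of the rates. In this section $C$ and $\gamma$ denote positive constants that depend only on the rates and may change from line to line.

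\subsection{A backward search}

After a time change we may assume $c\le1/2$. Let $\varphi(\eta)=c(0,\eta)$ if $\eta_0=0$, and $\varphi(\eta)=1-c(0,\eta)$ if $\eta_0=1$. Then $\varphi$ is increasing, and $\kappa\le\varphi\le1-\kappa$ for some $\kappa>0$.

Give each site a rate-one Poisson process of marks with uniform labels. A mark sets the spin to $1$ if its label is less than the corresponding translate of $\varphi$, and to $0$ otherwise. Call a mark \emph{blind} if its label lies outside $[\kappa,1-\kappa]$. The output of a blind mark does not depend on the configuration. Any other mark, at a site $u$, \emph{reads} the sites of $[u-R,u+R]$ and \emph{spans} the $2R$ bonds between them.

Fix $\ell>0$ and divide the ages into slabs $[j\ell,(j+1)\ell)$. A \emph{step} from $(v,j\ell)$ follows queries backward through one slab. Each query visits the next older mark at its site within the slab. A blind mark answers it, and any other mark queries the sites that it reads. The sites at which a query reaches age $(j+1)\ell$ are the \emph{inputs} of the step.

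The step \emph{stops} if the spin at $(v,j\ell)$ is the same when all inputs are $0$ as when all are $1$. By monotonicity, the spin is then known. Otherwise, a new step is launched from $(u,(j+1)\ell)$ for each input $u$. The \emph{search from} $J\subset\Z$ consists of the steps from $(v,0)$, $v\in J$, and all their descendants. Let $\NN(J)$ be the number of marks that it visits.

\begin{lemma}\label{le:moment}
There are $\ell,\lambda>0$ such that every search from a finite interval $J$ terminates almost surely and satisfies $\E e^{\lambda\NN(J)}\le C^{|J|}$.
\end{lemma}

The proof is a standard block argument, given in Appendix \ref{ap:block}. We fix such $\ell$ and $\lambda$. By the lemma, there is almost surely a unique trajectory consistent with the marks, and its value $\eta$ at age $0$ has law $\mu$.

Let $\T$ record this trajectory together with the ages of all marks. The likelihood of $\T$ is a product over the marks, so the labels can be resampled independently given $\T$. The next lemma uses this to make marks blind without changing the trajectory.

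\begin{lemma}\label{le:flag}
For some $\delta>0$, the true labels can be constructed together with \emph{preliminary labels} and \emph{flags} so that the following hold:
\begin{enumerate}[(i)]
\item Given $\T$ and the preliminary labels, the marks are flagged independently with probability $\delta$.
\item Flagged marks are blind for the true labels. The true search from any set visits only marks visited by the search that uses the preliminary labels.
\item The number $\NN'(J)$ of marks visited by the preliminary search from a finite interval $J$ satisfies $\P(\NN'(J)\ge n)\le C^{|J|}e^{-\lambda n/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give each mark a uniform variable $V$, independently of $\T$. Assign it the label $\varphi V$ if its output in $\T$ is $1$, and the label $1-(1-\varphi)V$ otherwise. Here $\varphi$ is evaluated on the trajectory just before the mark. Given the ages of all marks and everything older than this mark, the output is Bernoulli with parameter $\varphi$, so the new label is uniform. The new labels are therefore independent, uniform and consistent with $\T$, and we take them as the true labels. Note that a mark with $V<\kappa$ is blind.

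Let $\delta\le\kappa$. Generate $V$ from a flag of probability $\delta$ and an independent variable $V'$ that is uniform on $(\delta,1)$. For an unflagged mark set $V=V'$, and for a flagged mark take $V$ uniform on $(0,\delta)$. The preliminary labels are obtained by using $V'$ in place of $V$. This gives (i).

To pass from the preliminary labels to the true ones, we make some marks blind with the outputs they have in $\T$. This can only remove queries from a step. Also, within a slab, the trajectory lies between the evolutions started from $\mathbf 0$ and from $\mathbf 1$. The change can only raise the former and lower the latter. So a step that stopped before still stops, and (ii) follows.

Given $\T$, the event that a search visits at least $n$ marks is decided by revealing at most $n$ labels. The law of $V'$ has density at most $(1-\delta)^{-1}$. Hence $\P(\NN'(J)\ge n)\le(1-\delta)^{-n}\P(\NN(J)\ge n)$. For small $\delta$, Lemma \ref{le:moment} gives (iii).
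\end{proof}

\subsection{Cuts and blocks}

Call a bond a \emph{cut} if it is not spanned by any mark visited by the search from $\Z$. By translation invariance and Lemma \ref{le:flag}(iii), the preliminary search from $\Z$ visits a finite expected number of marks spanning a given bond. With positive probability all of them are flagged, and the bond is then a cut. By ergodicity, there are almost surely infinitely many cuts in both directions. We call the intervals between consecutive cuts \emph{blocks}.

A \emph{pattern} $x$ prescribes the spins at finitely many sites. Write $\{x\text{ on }J\}$ for the event that $\eta$ has the prescribed values at those of these sites that lie in $J$. The youngest mark at a site is blind with a given output with probability $\kappa$, so
\begin{equation}\label{eq:energy}
\P(x\text{ on }J)\ge\kappa^{|J|}.
\end{equation}

Say that an interval $J$, finite or not, is \emph{closed} if the search from $J$ reads no site outside $J$. Define
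\begin{align*}
Z(J)&=\P(J\text{ is closed},\ x\text{ on }J),\\
K(J)&=\P(J\text{ is closed},\ x\text{ on }J,\text{ and the search from $J$ spans every bond inside }J).
\end{align*}
Both events depend only on the marks in $J$. A bond is a cut exactly when the half-lines on its two sides are closed. It follows that, conditionally on $x$, the histories on the two sides of a cut are independent, and a block $J$ carries the weight $K(J)$. As in \eqref{eq:energy}, we have $K(\{v\})\ge\kappa$ and $Z(J)\ge\kappa^{|J|}$.

\begin{lemma}\label{le:gap}
For every pattern and every finite interval $J$, we have $K(J)\le Ce^{-\gamma|J|}Z(J)$.
\end{lemma}

\begin{proof}
Let $L=|J|$. We may assume $L\ge9$. By Lemma \ref{le:flag}(iii) and \eqref{eq:energy}, there is a constant $M$ such that
\[
\P\big(\NN'(J)>ML\,\big|\,x\text{ on }J\big)\le e^{-L}.
\]
Condition on $\T$ and the preliminary labels, on the event that $x$ holds on $J$ and $\NN'(J)\le ML$. There are then at most $2RML$ pairs consisting of a mark visited by the preliminary search and a bond that it spans.

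At least half of the $L-1$ bonds inside $J$ are spanned by at most $8RM$ of these marks. Among those bonds we can choose at least $(L-1)/(4R)$ such that no mark spans two of them. For each chosen bond, independently, all its spanning marks are flagged with probability at least $\delta^{8RM}$. In that case the true search does not span the bond. Hence
\[
K(J)\le Ce^{-\gamma L}\,\P(x\text{ on }J).
\]

Next, one of the first $\lceil\sqrt L\rceil$ bonds inside $J$ is spanned by at most $2RM\sqrt L$ of the visited marks. The same holds for one of the last $\lceil\sqrt L\rceil$ bonds. Suppose that all the visited marks spanning these two bonds are flagged. Suppose also that the youngest mark is flagged at each site of $J$ not lying between them. Then $J$ is closed. Hence
\[
Z(J)\ge\tfrac12\,\delta^{C\sqrt L}\,\P(x\text{ on }J).
\]
The last two displays prove the lemma.
\end{proof}

\begin{lemma}\label{le:renew}
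Fix a pattern $x$ and an interval $I$, finite or not. Condition on $x$, on the bonds bounding $I$ being cuts, and on the positions of the cuts outside $I$. Then:
\begin{enumerate}[(i)]
\item Each interval $J\subset I$ is a block with probability at most $Ce^{-\gamma|J|}$.
\item Each bond inside $I$ is a cut with probability at least $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I_-$ and $I_+$ be the parts of $I$ to the left and right of $J$, and set $Z(\emptyset)=1$. The probability in (i) equals $Z(I_-)K(J)Z(I_+)/Z(I)$. Since $Z(I)\ge Z(I_-)Z(J)Z(I_+)$, part (i) follows from Lemma \ref{le:gap}.

Let $p$ be the probability in (ii). By (i), there is a constant $M$ such that the bond lies inside a block of length greater than $M$ with probability at most $1/2$. Now let $J$ contain the bond, with $|J|\le M$. Then $K(J)\le1\le\kappa^{-M}\prod_{v\in J}K(\{v\})$. So the probability that $J$ is a block is at most $\kappa^{-M}$ times the probability that all its sites are separate blocks, which is at most $p$. There are at most $M^2$ such intervals. Therefore $1/2\le p+M^2\kappa^{-M}p$.
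\end{proof}

\subsection{Proof of continuity}

\begin{proof}[Proof of Theorem \ref{th:one}]
Let $x$ and $x'$ be patterns that leave the origin free and prescribe the same values on $[-n,n]\setminus\{0\}$. Take two independent copies of the system, conditioned on $x$ and on $x'$ respectively.

In each copy, reveal the cuts up to the first one to the right of $-n$. As long as the last revealed cuts of the two copies differ, advance the copy that is behind to its first cut at or beyond the last revealed cut of the other. By Lemma \ref{le:renew}(ii), each round ends in a common cut with conditional probability at least $\gamma$. By Lemma \ref{le:renew}(i), the initial displacements and the overshoot in each round have uniformly exponential conditional tails. So the two copies have a common cut in $[-n,0]$ except with probability at most $Ce^{-\gamma n}$. By the mirror argument, the same holds for $[0,n]$.

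When both exist, let $I$ be the interval between the leftmost common cut in $[-n,0]$ and the rightmost common cut in $[0,n]$. The event that $I$ takes a given value depends only on the cuts bounding that interval and the cuts outside it. Given $I$, the marks in $I$ therefore have the same law in both copies: they are conditioned on $I$ being closed and on $x$ holding on $I$. Hence
\begin{equation}\label{eq:cont}
|\mu(\eta_0=1\,|\,x)-\mu(\eta_0=1\,|\,x')|\le Ce^{-\gamma n}.
\end{equation}

By two applications of Lemma \ref{le:renew}(ii), the set $\{0\}$ is a block with conditional probability at least $\gamma^2$. Given this, each value of $\eta_0$ has probability at least $\kappa$. Thus $\mu(\eta_0=1\,|\,x)$ is bounded away from $0$ and $1$, uniformly in $x$.

By \eqref{eq:cont}, the conditional probabilities given the spins in $[-n,n]\setminus\{0\}$ converge uniformly as $n\to\infty$. By martingale convergence, their limit is a version $g$ with the stated properties.
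\end{proof}

\appendix
\section{Proof of the exponential moment bound}\label{ap:block}

\begin{proof}[Proof of Lemma \ref{le:moment}]
Let $w=\lceil\alpha\ell\rceil$, and tile space and age by the boxes $[iw,(i+1)w)\times[j\ell,(j+1)\ell)$. A \emph{chain} is a sequence of marks in one slab, with increasing ages and with consecutive sites at distance at most $R$. Call a box \emph{bad} if either of the following holds:
\begin{enumerate}[(a)]
\item Some chain starts in the box and reaches distance at least $w-R$ from its starting site.
\item The step from $(v,j\ell)$ does not stop for some site $v$ of the box.
\end{enumerate}
Whether a box is bad is determined by the marks in that box and its two horizontal neighbors.

The expected number of chains of $n$ marks starting in a box is at most $w(2R+1)^n\ell^n/n!$. So for a large fixed $\alpha$, the probability of (a) tends to $0$ as $\ell\to\infty$. By monotonicity and exponential ergodicity, (b) has probability at most $Cwe^{-\gamma\ell}$. Thus, for any $p\in(0,1)$, we can choose $\ell$ so that $w>R$ and a box is bad with probability at most $p$.

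Measure distance between boxes by the maximum norm of their indices. Let $\mathcal C$ consist of the boxes of the first slab that meet $J$, together with all bad boxes that can be reached from them by jumps of length at most $3$ between bad boxes.

A step launched in a box that is not bad stays within the adjacent boxes and stops. For any other step, consider the chain leading to a visited mark. Every box that this chain enters at distance at least $2$ from the box of that mark is bad, by (a). By induction, every step is launched within distance $3$ of $\mathcal C$, and every visited mark lies within distance $4$ of $\mathcal C$.

For an absolute constant $C_0$, there are at most $C_0^j$ possible values of $\mathcal C$ with $j$ boxes. Each has probability at most $p^{(j-|J|)/3}$, because boxes whose indices $i$ agree modulo $3$ are independent. The same count shows that $\mathcal C$ is almost surely finite for small $p$, so the search terminates.

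The number of marks within distance $4$ of a fixed set of $j$ boxes is Poisson with mean at most $81w\ell j$. By the Cauchy--Schwarz inequality,
\[
\E e^{\lambda\NN(J)}\le\sum_{j\ge1}C_0^j\,p^{(j-|J|)/6}\exp\big(41w\ell j(e^{2\lambda}-1)\big).
\]
Choose $p$ with $C_0p^{1/6}\le1/4$, and then choose $\ell$ as above. Finally, choose $\lambda$ so that the exponential factor is at most $2^j$. The sum is then at most $p^{-|J|/6}$.
\end{proof}

\end{document}
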